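\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\He}{H_{\rm eff}}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\ev}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
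\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Momentum distribution of the ground state]{The momentum distribution of the ground state of an electron gas in the mean-field regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mean-field version of the Daniel--Vosko formula for the true ground state of the Coulomb gas on the $3$-dimensional torus, at every momentum and for every coupling strength. The formula was known only for trial states. The error is $O(k_F^{-2+\delta})$ times the inverse energy distance from the Fermi surface, and the exponent $2$ is optimal. We also show that the ground state is unique, is separated by a gap of order one, and is approximated in norm by the trial state of Christiansen, Hainzl and Nam. For the trial state itself we obtain the optimal exponent for all potentials with nonnegative square-summable Fourier coefficients. An example shows that the ground state formula fails in this larger class.
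\end{abstract}
\maketitle

\section{Introduction and main result}
\subsection{Introduction}
Let $B_F=\{p\in\Z^3:|p|\le k_F\}$ and $N=|B_F|$. On the space $\cH_N$ of $N$ spinless fermions on the torus of side $2\pi$ we study
\[
H_N=\sum_{j=1}^N(-\Delta_{x_j})+k_F^{-1}\sum_{i<j}V(x_i-x_j),\qquad V(x)=(2\pi)^{-3}\sum_{k\in\Z^3}\hat V_ke^{ik\cdot x},
\]
as $k_F\to\infty$. We always assume
\begin{equation}\label{L2}
\hat V_0=0,\qquad 0\le\hat V_k=\hat V_{-k},\qquad \|\hat V\|_{\ell^2}<\infty .
\end{equation}
For the ground state we assume in addition
\begin{equation}\label{Coul}
\hat V_k\le C|k|^{-2},\qquad\text{and $\hat V$ is summable or a nonincreasing function of $|k|>0$.}
\end{equation}
This includes the Coulomb potential $\hat V_k=g|k|^{-2}$ for every $g>0$. For $k\neq0$ put
\[
L_k=(B_F+k)\setminus B_F,\quad \la_{k,p}=\frac{|p|^2-|p-k|^2}{2},\quad v_k=\frac{\hat V_k}{(2\pi)^3k_F},\quad Q_k(t)=\sum_{p\in L_k}\frac{v_k\la_{k,p}}{t^2+\la_{k,p}^2},
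\]
and $v_0=0$. With $\kappa=\frac12(\min_{p\notin B_F}|p|^2+\max_{p\in B_F}|p|^2)$, we measure the distance from the Fermi surface by
\[
\om_p=m(p)^{-1}=\big||p|^2-\kappa\big|\ge\tfrac12,\qquad w_p=1+\om_p/k_F .
\]
Thus $2\la_{k,p}=\om_p+\om_{p-k}$ for $p\in L_k$.

Let $\Omega$ be the Slater determinant of the plane waves in $B_F$, let $E_{FS}$ be its energy, and let $E_N=\inf\sigma(H_N)$. The correlation energy $E_N-E_{FS}$ was determined for regular potentials in \cite{BNPSS20,BNPSS21,BPSS,CHN1}. For radially decreasing potentials bounded by the Coulomb potential, Christiansen, Hainzl and Nam \cite{CHN2,CHN3} proved $E_N=E_{FS}+E_*+O(k_F^{5/6+\delta})$, where $E_*=E_{\rm corr,bos}+E_{\rm corr,ex}$ and
\[
E_{\rm corr,bos}=\frac1\pi\sum_{k\ne0}\int_0^\infty\big(\log(1+Q_k)-Q_k\big)dt,\qquad
E_{\rm corr,ex}=\frac14\sum_{k\neq0}\sum_{p,q\in L_k}\frac{v_kv_{p+q-k}}{\la_{k,p}+\la_{k,q}} .
\]
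An upper bound in the thermodynamic limit was obtained recently in \cite{BLPS}.

The momentum distribution was predicted by Daniel and Vosko \cite{DV}; see also \cite{Lam}. Benedikter and Lill \cite{BL} derived it for a trial state, with $\hat V$ of compact support. For the trial state of \cite{CHN2}, Benedikter, Lill and Naidu \cite{BLN} obtained it at momentum $\xi$ with error $k_F^{-7/6+\delta}m(\xi)$ for the Coulomb potential, and $k_F^{-2+\delta}m(\xi)$ for summable $\hat V$. Ou Yang \cite{OY} gave the error $k_F^{-3/2+\delta}m(\xi)$ under \eqref{L2} alone. A trial state for the dilute gas is treated in \cite{BGLL}. It is conjectured in \cite{BLN} that the formula holds for the ground state. As noted there, the known energy asymptotics are too coarse for this, because the kinetic gap is only of order one. We prove the conjecture.

\subsection{Trial state}
Let $a_p$ be the annihilation operator of the plane wave of momentum $p$. Put $c_p=a_p$ for $p\notin B_F$ and $c_p=a_p^*$ for $p\in B_F$, so that $c_p\Omega=0$. For a real vector $\varphi$ on $L_k$ let
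\[
b_{k,u}=c_{u-k}c_u,\qquad b_k(\varphi)=\sum_{u\in L_k}\varphi_ub_{k,u},\qquad b_{-k}(\varphi)=\sum_{u\in L_k}\varphi_ub_{-k,-u}.
\]
Here and below $L_{-k}$ is identified with $L_k$ by $u\mapsto-u$. On $\ell^2(L_k)$, with basis $(e_u)$ and $\one=\sum e_u$, define $h_ke_u=\la_{k,u}e_u$, $P_k=\frac12v_k|\one\rangle\langle\one|$ and
\[
K_k=-\tfrac12\log\Big(h_k^{-1/2}\big(h_k^{1/2}(h_k+2P_k)h_k^{1/2}\big)^{1/2}h_k^{-1/2}\Big),\qquad S_k=\sinh(-K_k).
\]
The trial state of \cite{CHN2} is $\Psi_N=U\Omega$, where
\[
U=e^{-\cK},\qquad \cK=T^*-T,\qquad T=\frac12\sum_{k\ne0}\sum_{p,q\in L_k}K_k(p,q)\,b_{k,p}^*b_{-k,-q}^* .
\]

\subsection{Main result}
For a normalized $\Psi$ let $n_\Psi(\xi)=\|c_\xi\Psi\|^2$. This is the probability of a particle at $\xi\notin B_F$, or of a hole at $\xi\in B_F$. Let $\cI_\xi$ be the set of pairs $(k,\zeta)$ with $\zeta\in L_k\cap\{\xi,\xi+k\}$. The bosonization and exchange contributions are
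\begin{align*}
n_{\rm b}(\xi)&=\sum_{(k,\zeta)\in\cI_\xi}\frac{v_k}{2\pi}\int_0^\infty\frac{t^2-\la_{k,\zeta}^2}{(t^2+\la_{k,\zeta}^2)^2}\frac{dt}{1+Q_k(t)},\\
n_{\rm ex}(\xi)&=-\frac14\sum_{(k,\zeta)\in\cI_\xi}\sum_{u\in L_k}\frac{v_kv_l}{(\la_{k,\zeta}+\la_{k,u})^2},\qquad
\tilde n_{\rm ex}(\xi)=-\sum_{(k,\zeta)\in\cI_\xi}\sum_{u\in L_k}S_k(\zeta,u)S_l(\zeta,u),
\end{align*}
where $l=\zeta+u-k$. Note that $\zeta,u\in L_l$ and $\la_{l,\zeta}+\la_{l,u}=\la_{k,\zeta}+\la_{k,u}$. The term $\tilde n_{\rm ex}$ is a screened version of $n_{\rm ex}$.

\begin{thm}[Ground state]\label{thm:gs}
Assume \eqref{L2} and \eqref{Coul}. For large $k_F$, the operator $H_N$ has a nondegenerate ground state $\Psi$, and its spectral gap is at least $1-o(1)$. For every $\delta>0$ and all $\xi\in\Z^3$,
\begin{align}
|n_\Psi(\xi)-n_{\rm b}(\xi)-n_{\rm ex}(\xi)|&\le C_{\delta,V}\,k_F^{-2+\delta}\,m(\xi),\label{main1}\\
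|n_\Psi(\xi)-n_{\rm b}(\xi)-\tilde n_{\rm ex}(\xi)|&\le C_{\delta,V}\,k_F^{-5/2+\delta}\,m(\xi)^{1/2}w_\xi^{-3/2}.\label{main2}
\end{align}
The sum over $\xi$ of either left side is at most $C_{\delta,V}k_F^{-1+\delta}$. Moreover, for a suitable phase of $\Psi$,
\[
\|\Psi-\Psi_N\|\le C_{\delta,V}k_F^{-1+\delta},\qquad |E_N-E_{FS}-E_*|\le C_{\delta,V}k_F^{-1/2+\delta}.
\]
\end{thm}

\begin{thm}[Trial state]\label{thm:trial}
Assume only \eqref{L2}. Then \eqref{main1} holds with $\Psi_N$ in place of $\Psi$. More precisely,
\[
|n_{\Psi_N}(\xi)-n_{\rm b}(\xi)-\tilde n_{\rm ex}(\xi)|\le C_{\delta,V}\,k_F^{-3+\delta}w_\xi^{-1}.
\]
\end{thm}

\begin{prop}[Sharpness]\label{prop:sharp}
Let $k_F$ be large.
\begin{enumerate}
\item[(a)] Assume \eqref{L2}, \eqref{Coul} and $\hat V_{(0,1,0)}>0$. If $k_F$ is an integer and $\xi=(k_F,1,0)$, then $m(\xi)=2$ and the left side of \eqref{main1} is at least $ck_F^{-2}$, for both $\Psi$ and $\Psi_N$.
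\item[(b)] If $\hat V_k=g|k|^{-2}$ and $||\xi|-k_F|\le D$, then $n_{\rm b}(\xi)+\tilde n_{\rm ex}(\xi)\ge c_{g,D}k_F^{-2}$.
\item[(c)] Let $\hat V_k=gk_3^2|k|^{-4}$ with $g>16\pi^2$, and let $k_F$ be an integer. Then no ground state satisfies $|n_\Psi-n_{\rm b}-n_{\rm ex}|\le k_F^{-5/4}m$ on $\Z^3$.
\end{enumerate}
\end{prop}

\begin{remark}
We shall see that $0\le n_{\rm b}+\tilde n_{\rm ex}\le C_\delta k_F^{-2+\delta}$ uniformly in $\xi$. So the occupation numbers of the ground state jump by $1-O(k_F^{-2+\delta})$ at the Fermi surface. By (b), the bound \eqref{main2} has relative error $O(k_F^{-1/2+\delta})$ near the Fermi surface, even at the lattice points closest to it. Summing against any bounded $f$ gives the observables $\sum_\xi f(\xi)n_\Psi(\xi)$ considered in \cite{OY}.
\end{remark}

\begin{remark}
Our $n_{\rm ex}$ is that of \cite{OY} and our $n_{\rm b}$ is that of \cite{BLN}. The expression for $n_{\rm b}$ displayed in \cite[Theorem 1.1]{OY} is four times ours. We derive the constant in Section \ref{sec:trial}.
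\end{remark}

\begin{remark}
By (c), the second half of \eqref{Coul} cannot simply be dropped. We do not treat ground states for potentials more singular than the Coulomb potential, and we do not claim that the exponent in \eqref{main2} is optimal. The proof uses $\om_p\ge\frac12$ and says nothing about the thermodynamic limit.
\end{remark}

\noindent\textbf{Strategy of proof.}
We write the Hamiltonian as a sum of squares $\sum_p\om_pA_p^*A_p$ of dressed annihilation operators, plus remainders. Factorizations of this kind are due to \cite{CHN3}; ours uses a single family of squares. The remainders are controlled with anticommutators of cubic operators, as in \cite{CHN2,Chr}, and with the divisor bound for lattice points on circles (cf.\ \cite{BR}). This shows that states with more than $k_F^\epsilon$ excitations have high energy (Section \ref{sec:fact}). On the remaining states the conjugation by $U$ is accurate to $o(1)$, which gives the gap (Section \ref{sec:gap}). Finally we estimate $A_p\Psi$ for each $p$ by a pull-through formula, a device from nonrelativistic quantum electrodynamics \cite{BFS}. The estimate is iterated, in the spirit of the bootstrap of \cite{BL,BLN} (Section \ref{sec:pull}).

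\section{Preliminaries}
\subsection{Notation}
Throughout, $k_F$ is large and constants are uniform in all momenta. We write $x\prec y$ if $x\le C_\epsilon k_F^\epsilon y$ for every $\epsilon>0$. For symmetric operators this is meant in the sense of forms. We write $p\sim q$ if exactly one of $p,q$ lies in $B_F$, and put
\[
\nu_p^2=\sum_{q\sim p}v_{p-q}^2\le Ck_F^{-2},\qquad \sigma_p=\nu_pw_p^{-1/2},
\]
\[
n_p=c_p^*c_p,\qquad \cN=\sum_pn_p,\qquad \cN_+=\cN+1,\qquad H_0=\sum_p\om_pn_p .
\]
We work in the Fock space sectors with at most $2N$ particles, where $\cN\le3N$. Colons denote normal ordering in the $c_p$, and $\ev O$ is the expectation in the vector under discussion. For fixed $k_F$ the interaction is infinitesimally $H_0$-bounded. Algebraic identities are checked on finite combinations of Slater determinants and then extend to the form domain of $H_0$.

For an operator, $O=\cO(x)$ means that for some fixed $a$ we have $\|\cN_+^sO\cN_+^{-s-a}\|\prec x$ for all real $s$. This notation respects adjoints and products. If $O$ changes $\cN$ by a bounded amount, it suffices to check one $s$. For a vector, $\Xi=\cO(x)$ means $\|\cN_+^s\Xi\|\prec x$ for all $s$. We use two rules repeatedly.
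\begin{enumerate}
\item[(R)] We have $\sum_y\|c_y\Xi\|^2=\|\cN^{1/2}\Xi\|^2$ and, by duality, $\|\sum_yc_y^*\Xi_y\|^2\le\sum_y\|\cN_+^{1/2}\Xi_y\|^2$. Hence if $O_y=\cO(x_y)$, then $\sum c_y^*O_y$ and $\sum O_yc_y$ are $\cO(\|x\|_{\ell^2})$. Applying this twice, a normal-ordered cubic polynomial of fixed total momentum is $\cO$ of the $\ell^2$-norm of its kernel.
\item[(I)] If $\Xi=\cO(k_F^C)$ and $\|\Xi\|\prec x$ with $x\ge k_F^{-C}$, then $\Xi=\cO(x)$, by H\"older's inequality.
\end{enumerate}

\subsection{Lattice sums}
From \cite[Proposition A.1]{CHN1} we take
\begin{equation}\label{lune}
|L_k|\le Ck_F^2\min\{|k|,k_F\},\qquad\sum_{u\in L_k}\la_{k,u}^{-1}\le Ck_F .
\end{equation}

\begin{lemma}\label{lem:lat}
For $k\ne0$, $r\geq1$, $\Lambda\le4k_F^2$ and $|I|\le3N$,
\begin{gather}
\sum_p(\om_p\om_{p-k})^{-1}\prec1,\qquad\sum_{|q-p|\le r}\om_q^{-1}\prec r,\label{lat1}\\
\#\{p:\om_p\le\Lambda\}\prec k_F\Lambda,\qquad\sum_{p\in I}\om_p^{-1}\prec k_F,\qquad\sum_p(\om_pw_p)^{-1}\prec k_F,\label{lat2}\\
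\sum_{u\in L_k}(\om_p+\la_{k,u})^{-2}\prec w_p^{-1}.\label{lat3}
\end{gather}
The matrix $v_{p-q}(\om_p\om_q)^{-1/2}$ has norm $\prec k_F^{-1}$ on $\ell^2(\Z^3)$.
\end{lemma}
\begin{proof}
If $n,|k|\le k_F^C$, the system $|p|^2=n$, $k\cdot p=j$ has $\prec1$ integer solutions. Indeed, choose an integer vector $a\perp k$ with $0<|a|\le|k|$. A solution is determined by $x=(k\times a)\cdot p$ and $y=a\cdot p$, which satisfy $x^2+|k|^2y^2=|a|^2(n|k|^2-j^2)=:M$. For $M\ge1$ the number of such pairs is at most six times the number of divisors of $M$.

Let $r\le k_F$. Slicing by spheres and coordinate planes gives $\#\{q:|q-p|\le r,\ \om_q\le\Lambda\}\prec r\Lambda$ for $\Lambda\le r^2$. Sum this dyadically in $\Lambda$; the points with $\om_q>r^2$ contribute $O(r)$. This proves the second bound in \eqref{lat1} for $r\le k_F$. The case $r>k_F$ and \eqref{lat2} follow, since $\om_q\ge c|q|^2$ for $|q|\ge2k_F$.

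In the first sum in \eqref{lat1}, the terms with $|p|,|p-k|\le k_F^2$ give $\prec(\sum_{0\le n\le k_F^4}|n-\kappa|^{-1})^2\prec1$. The others are handled by Cauchy--Schwarz, using $\sum_{|p|>k_F^2}\om_p^{-2}\le Ck_F^{-2}$ and $\sum_p\om_p^{-2}\prec k_F$. Since $\la_{k,u}^2\ge\om_u\om_{u-k}$, \eqref{lat3} follows from \eqref{lat1} and \eqref{lune}. Finally,
\[
\sum_{k,p}\frac{v_k|f_pg_{p-k}|}{(\om_p\om_{p-k})^{1/2}}\prec\sum_kv_k\Big(\sum_p|f_pg_{p-k}|^2\Big)^{1/2}\le\|v\|_2\|f\|_2\|g\|_2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:coul}
Suppose $\hat V_k\le C|k|^{-2}$. Then the matrix $v_{p-q}\om_q^{-1/2}$ has norm $\prec k_F^{-1}$ (we call this the Hardy bound). For $R\ge\frac12$,
\begin{gather}
\sum_{|k|>R}v_k\om_{p-k}^{-1}\prec(k_FR)^{-1},\qquad\sum_{|k|\le k_F}v_k\om_{p-k}^{-1/2}\prec k_F^{-1},\qquad\sum_qv_{p-q}\sigma_q\prec k_F^{-2},\label{c1}\\
\nu_p^2\le Ck_F^{-2}w_p^{-1},\qquad\sum_p\nu_p^2=2\sum_kv_k^2|L_k|\prec1.\label{c2}
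\end{gather}
In particular $\sigma_p\le C(k_Fw_p)^{-1}$, and $\sum_p\om_p^j\sigma_p^2\prec k_F^j$ for $j=-1,0,1$.
\end{lemma}
\begin{proof}
The first two bounds in \eqref{c1} follow from \eqref{lat1} by dyadic summation and Cauchy--Schwarz. Let $d=||p|-k_F|$, so that $w_p$ is comparable to $1+d+d^2/k_F$. If $q\sim p$ then $|p-q|\ge\max\{1,d\}$, and one of $p,q$ lies in $B_F$. Hence $\nu_p^2\le Ck_F^{-2}\min\{(1+d)^{-1},k_F^3d^{-4}\}$. With \eqref{lune} this gives \eqref{c2}. A ball of radius $r\le k_F$ contains $O(r^2d)$ lattice points within distance $d\ge1$ of the Fermi sphere. Hence $\sum_{|k|\le k_F}v_k/w_{p-k}\prec k_F^{-1}$. For $|k|>k_F$ the same follows from $w_q^{-1}\le k_F\om_q^{-1}$. This proves the last bound in \eqref{c1}.

For the Hardy bound, consider first $r\le|p-q|<2r$ with $r\le4k_F$. By Cauchy--Schwarz the squared norm is at most $\sup_p\sum_qv_{p-q}\om_q^{-1}\cdot\sup_q\sum_pv_{p-q}\prec(k_Fr)^{-1}\cdot r/k_F$. The part with $|p-q|\ge4k_F$, $|q|\le2k_F$ has Hilbert--Schmidt norm $\prec k_F^{-1}$. For $|q|>2k_F$ the entries are at most $Ck_F^{-1}|p-q|^{-2}|q|^{-1}$, and Schur's test with $(1+|p|)^{-3/2}$ applies.
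\end{proof}

\subsection{One-body operators}
By \cite[Propositions 3.4 and 3.5]{CHN2},
\begin{equation}\label{Kbd}
\frac1{1+Q_k(0)}\,\frac{v_k}{2(\la_{k,p}+\la_{k,q})}\le-K_k(p,q)\le\frac{v_k}{2(\la_{k,p}+\la_{k,q})},
\end{equation}
and $Q_k(0)\le C\hat V_k$ by \eqref{lune}. Call a family of matrices $\varphi_k$ \emph{admissible} if $|\varphi_k(p,q)|\le Cv_k/(\la_{k,p}+\la_{k,q})$. Then the row sums and the Hilbert--Schmidt norm of $\varphi_k$ are $O(\hat V_k)$. Since $(\la+\la'')(\la'+\la'')\ge\la''(\la+\la')$, a product of admissible families is admissible with an extra factor $C\hat V_k$. So $e^{tK}-1$ is admissible for bounded $t$. All admissible families below are linear combinations of these and of $K$. Put
\[
\tau_k=\tfrac12(e^{-2K_k}-1).
\]
The entries of $\tau_k$ and of $S_k$ are nonnegative and equal
\begin{equation}\label{first}
\big(1+O(\hat V_k)\big)\frac{v_k}{2(\la_{k,p}+\la_{k,q})}.
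\end{equation}
The definition of $K_k$ gives $e^{-2K}he^{-2K}=h+2P$, that is,
\begin{equation}\label{ric}
h\tau+\tau h+2\tau h\tau=P .
\end{equation}
Also $e^{-2K}=h^{-1/2}(h^2+2h^{1/2}Ph^{1/2})^{1/2}h^{-1/2}$. The formula $A^{-1/2}=\frac2\pi\int_0^\infty(A+t^2)^{-1}dt$ and the rank-one resolvent identity give, with $\la=\la_{k,p}$ and $\la'=\la_{k,q}$,
\begin{equation}\label{int}
(e^{-2K_k}-1)(p,q)=\int_0^\infty t^2\,d\mu,\quad(1-e^{2K_k})(p,q)=\int_0^\infty\la\la'\,d\mu,\quad d\mu=\frac{(2v_k/\pi)\,dt}{(1+Q_k)(t^2+\la^2)(t^2+\la'^2)} .
\end{equation}

\subsection{The Hamiltonian}
For $k\ne0$ write $\rho_k=\sum_pa_{p-k}^*a_p=B_k+B_{-k}^*+D_k$ with $B_k=b_k(\one)$. Then $D_k=D_{-k}^*$ has the form $\sum_u\pm c_{u\mp k}^*c_u$. It commutes with $\cN$, with $b_k^*(\varphi)$ and with $b_{-k}(\varphi)$, and $\|D_k\Xi\|\le\|\cN\Xi\|$. Let $\cN_k=\sum_ub_{k,u}^*b_{k,u}$, so that $\cN_k\le\cN$ and $\sum_k\cN_k\le\cN^2$. Cauchy--Schwarz and the anticommutation relations give
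\begin{equation}\label{b1}
\|b_k(\varphi)\Xi\|\le\|\varphi\|_2\|\cN_k^{1/2}\Xi\|,\qquad\|b_k^*(\varphi)\Xi\|^2\le\|b_k(\varphi)\Xi\|^2+\|\varphi\|_2^2\|\Xi\|^2 .
\end{equation}
If $\|\varphi_k\|_\infty\le1$, then Cauchy--Schwarz with the weights $\la_{k,u}$ and \eqref{lune} give
\begin{equation}\label{b2}
\|b_k(\varphi_k)\Xi\|^2\le Ck_F\ev{H_0},\qquad\sum_k\|b_k(\varphi_k)\Xi\|^2\le Ck_F\ev{\cN H_0}.
\end{equation}

Let $\Sigma_p=\sum_{q\in B_F}v_{p-q}$ and let $\Sigma_*$ be any constant. Normal ordering shows that $H_N-E_{FS}$ is the restriction to $\cH_N$ of
\[
H=H_0+W+\Delta,\qquad W=\frac12\sum_kv_k\no{\rho_k^*\rho_k},\qquad\Delta=-\sum_p(\Sigma_p-\Sigma_*)\no{a_p^*a_p}=:\sum_p\delta_pn_p .
\]
We split $W=W_B+\cC+\cQ$, where
\[
W_B=\sum_kv_k\big(B_k^*B_k+\Re B_kB_{-k}\big),\qquad\cC=2\Re\sum_kv_kD_k^*B_k,\qquad\cQ=\frac12\sum_kv_k\no{D_k^*D_k}.
\]
The second half of \eqref{Coul} is used only in the next lemma.

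\begin{lemma}\label{lem:exch}
Under \eqref{Coul} one can choose $\Sigma_*$ so that $|\delta_p|\prec k_F^{-1}w_p$.
\end{lemma}
\begin{proof}
If $\hat V$ is summable, take $\Sigma_*=0$. Otherwise $\hat V_k=\mu([|k|,\infty))$ for $k\neq 0$, where $\mu$ is a positive measure on $[1,\infty)$ with $\mu([r,\infty))\le Cr^{-2}$. Then $(2\pi)^3k_F\Sigma_p=\int\#\{q\in B_F:0<|p-q|\le r\}\,d\mu(r)$. Up to $O(\min\{r,k_F\}^2)$, this count is the volume of the intersection of two balls. That volume is a function of $|p|$ with Lipschitz constant $O(\min\{r,k_F\}^2)$. Since $\int\min\{r,k_F\}^2d\mu\le C\log k_F$, we obtain $|\Sigma_p-\Sigma_*|\prec k_F^{-1}(1+||p|-k_F|)$ for a suitable $\Sigma_*$.
\end{proof}

\section{The trial state: bosonization and exchange contributions}\label{sec:trial}
In this section we assume only \eqref{L2}.

\subsection{Dressed operators}
For admissible $\varphi,\psi$ and $u\in L_k$ let $Z_{k,u}=b_k(\varphi_ke_u)+b_{-k}^*(\psi_ke_u)$. For $p\notin B_F$ and $q\in B_F$ put $Z_{pq}=-Z_{qp}=Z_{p-q,p}$, and define
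\[
d_p=d_p[\varphi,\psi]=\sum_{q\sim p}c_q^*Z_{pq}.
\]
From now on $s=q+r-p$ and $\Theta=\om_p+\om_q+\om_r+\om_s$. Written out,
\[
Z_{pq}=\sum_{r\sim p}f_p(q,r)c_s^*c_r^*+\sum_{r\not\sim p}f_p(q,r)c_sc_r .
\]
Here $f_p(q,r)$ is an entry of $\psi$ in the first sum and of $\varphi$ in the second. It vanishes unless $q\sim p$ and $r\sim s$, and $|f_p|\le Cv_{p-q}/\Theta$. For fixed $q$, the pair $\{r,s\}$ runs through the particle--hole pairs of momentum $\pm(p-q)$. So \eqref{lat3}, \eqref{lune} and (R) give
\begin{equation}\label{f}
\|f_p\|_2\prec\sigma_p,\qquad\|\Theta^{1/2}f_p\|_2\le Ck_F^{1/2}\nu_p,\qquad d_p=\cO(\sigma_p).
\end{equation}

For $p\notin B_F$ we have $d_p=\sum f_p(q,r)a_qa_s^*a_r$. For $p\in B_F$ the same holds with $a$ and $a^*$ interchanged. This interchange preserves the form of $W$ and $\cK$, so we write commutators for $p\notin B_F$ only.

Let $M$ be $W$ or $-\cK$. It is a normal-ordered sum of products of two bilinears $a_{y+l}^*a_y$ and $a_{z-l}^*a_z$. The coefficients are bounded by $v_l$ for $W$, and by $Cv_l$ divided by the sum of the four $\om$'s for $\cK$. In the Wick expansion of $[d_p,M]$ the uncontracted terms cancel. The other terms are of five types.
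\begin{enumerate}
\item[(W1)] One leg $c^\#$ of $d_p$ is contracted. It is replaced by $[c^\#,M]$, and the product is normal ordered.
\item[(W2)] The legs $r,s$ are contracted with the same bilinear. These terms are obtained by treating the $b_{k,u}$ as bosons.
\item[(W3)] The legs $q,s$ are contracted with the same bilinear, whose momentum is then $\pm(p-r)$.
\item[(W4)] Two legs are contracted with different bilinears. Fix the third leg. The new kernel is obtained by applying to $f_p$, in one of the contracted variables, a matrix bounded by $Cv_{y-y'}$ for $W$, and by $Cv_{y-y'}/(\om_y+\om_{y'})$ for $\cK$.
\item[(W5)] All three legs are contracted, which gives a multiple of $c_p$. Only $q,r\sim p$ contribute, and $\pm l\in\{p-q,p-r\}$.
\end{enumerate}

\begin{lemma}\label{lem:gron}
For $|t|\le1$ and real $j$, $\|\cN_+^je^{t\cK}\cN_+^{-j}\|\le C_j$.
\end{lemma}
\begin{proof}
This is the argument of \cite{CHN2,Chr}. With $d_p=d_p[0,K]$ we have $[c_p,T]=d_p$ and $T=\frac14\sum c_p^*d_p$. In the normal ordering of $\{d_p^*,d_p\}$ the terms of degree six cancel. There remain a constant, a one-body operator, and $\sum_y\{c_y,d_p\}\{c_y,d_p\}^*$. Each is bounded by $C\|f_p\|_2^2\cN_+$. Since $\sum_p\|f_p\|_2^2\le C\sum_k\|K_k\|_{\rm HS}^2\le C$, we get $|\langle\Xi,T\Xi'\rangle|\le C\|\cN_+^{1/2}\Xi\|\|\cN_+^{1/2}\Xi'\|$. As $T$ raises $\cN$ by $4$, it follows that $\pm[\cK,\cN_+^{2j}]\le C_j\cN_+^{2j}$. Now apply Gr\"onwall's lemma.
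\end{proof}

\begin{prop}\label{prop:conj}
Let $\varphi-1$ and $\psi$ be admissible, and put
\begin{equation}\label{rot}
\varphi'=\cosh K\,\varphi+\sinh K\,\psi,\qquad\psi'=\sinh K\,\varphi+\cosh K\,\psi .
\end{equation}
Then $U^*(c_p+d_p[\varphi-1,\psi])U=c_p+d_p[\varphi'-1,\psi']+\cO(k_F^{-1}\sigma_p)$.
\end{prop}
\begin{proof}
We have $[c_p,-\cK]=d_p[0,K]$. We claim that for admissible $\alpha,\beta$,
\[
[d_p[\alpha,\beta],-\cK]=d_p[K\beta,K\alpha]+\cO(k_F^{-1}\sigma_p).
\]
The main term is (W2). The terms (W1) are $\cO(\|f_p\|_2\sup_y\sigma_y)$, by (R) applied to the two other legs. In (W3) fix $r$. A column of $K_{p-r}$ has norm $\prec v_{p-r}$ by \eqref{lat3}. Also $\sum_{q:\,q\sim s}|f_p(q,r)|\prec\sigma_p$, by Cauchy--Schwarz and \eqref{lat3}. So the new kernel has norm $\prec\sigma_p\|v\|_2$. In (W4) it has norm $\prec k_F^{-1}\|f_p\|_2$ by Lemma \ref{lem:lat}. The coefficient in (W5) is $\prec\sigma_p^2$. This proves the claim.

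Define $\varphi_t,\psi_t$ by \eqref{rot} with $tK$ in place of $K$. By the claim and Lemma \ref{lem:gron}, the $t$-derivative of $e^{t\cK}(c_p+d_p[\varphi_{1-t}-1,\psi_{1-t}])e^{-t\cK}$ is $\cO(k_F^{-1}\sigma_p)$. Integrate over $[0,1]$.
\end{proof}

In particular, with $\hat d_p=d_p[\cosh K-1,\sinh K]$,
\begin{equation}\label{ct}
\tilde c_p:=U^*c_pU=c_p+\hat d_p+\cO(k_F^{-1}\sigma_p).
\end{equation}

\subsection{Proof of Theorem \ref{thm:trial}}
We have $\hat d_p\Omega=\sum_{q,r\sim p}f_p(q,r)c_q^*c_s^*c_r^*\Omega$, where $-f_p$ is an entry of $S$. Since $s$ is symmetric in $q,r$,
\begin{equation}\label{n0}
\|\hat d_p\Omega\|^2=\sum_{q,r\sim p}f_p(q,r)\big(f_p(q,r)-f_p(r,q)\big)=n_{\rm b}(p)+\tilde n_{\rm ex}(p).
\end{equation}
Indeed, the first part of the sum is $\sum_{\cI_p}S_k^2(\zeta,\zeta)$. This equals $n_{\rm b}(p)$, by $4S^2=e^{2K}+e^{-2K}-2$ and \eqref{int}. The second part is $\tilde n_{\rm ex}(p)$.

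By \eqref{ct}, $n_{\Psi_N}(p)=\|\tilde c_p\Omega\|^2$ differs from \eqref{n0} by $\prec k_F^{-1}\sigma_p^2\le Ck_F^{-3}w_p^{-1}$. Next use \eqref{first}, the symmetry in $q,r$, Cauchy--Schwarz in $r$ and \eqref{lat3}. They give
\begin{equation}\label{scr}
|\tilde n_{\rm ex}(p)-n_{\rm ex}(p)|\le C\sum_{q,r\sim p,\ s\not\sim p}\hat V_{p-q}v_{p-q}v_{p-r}\Theta^{-2}\prec k_F\nu_p^3\,m(p)\le Ck_F^{-2}m(p).
\end{equation}
Since $(k_Fw_p)^{-1}\le m(p)$, the theorem follows.\qed

\section{Factorization and lower bounds}\label{sec:fact}
From now on we assume \eqref{Coul}. Let $\cM=\cN_+(1+H_0/k_F)$.

\subsection{A priori estimates}
\begin{lemma}\label{lem:basic}
For $R\ge1$,
\begin{gather}
\cN^2\prec k_FH_0,\qquad\sum_kB_k^*B_k\prec k_FH_0,\qquad D_k^*D_k\prec k_F^{2/3}\cM,\label{ap1}\\
\sum_{|k|\le R}v_k|\ev{D_k^*D_k-\no{D_k^*D_k}}|\le\frac{CR}{k_F}\ev{\cN},\qquad\sum_{|k|>R}v_k|\ev{\no{D_k^*D_k}}|\prec\frac{\ev{\cN H_0}}{k_FR}.\label{ap2}
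\end{gather}
\end{lemma}
\begin{proof}
If $I$ is the set of excited modes, then $|I|^2\le\sum_I\om_p^{-1}\sum_I\om_p$. By \eqref{lat2} this gives the first bound.

The $B_k$ are the Fourier coefficients of $(\sum_{q\in B_F}e^{-iqx}c_q)(\sum_{p\notin B_F}e^{ipx}c_p)$. Split both factors into $O(\log k_F)$ pieces: the dyadic shells $2^{j-1}\le\om<2^j$ up to $\om\approx2k_F^2$, and one last piece, which does not meet $B_F$. In a product of pieces $i\le j$, the piece $i$ has operator norm $\prec(k_F2^i)^{1/2}$ by \eqref{lat2}. By Plancherel, the piece $j$ applied to $\Xi$ has $L^2_x$-norm at most $C2^{-j/2}\ev{H_0}^{1/2}$. This proves the second bound.

Write $D_k=\sum\pm c_{u'}^*c_u$ and let $\Lambda=k_F^{1/3}$. By \eqref{lat1} there are $\prec\Lambda^2$ terms with $\om_u,\om_{u'}\le\Lambda$. They contribute $\prec\Lambda^2\cN$ to $D_k^*D_k$. The terms with $\om_u>\Lambda$ contribute at most $\cN H_0/\Lambda$, by (R). For the sum $D'$ of the remaining terms we have $D'^*D'\le D'D'^*+\cN$, and the previous case applies to $D'^*$. This proves the third bound.

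Next, $0\le D_k^*D_k-\no{D_k^*D_k}\le\cN$. Finally, $\no{D_k^*D_k}$ is a sum of terms $\pm c_{p'}^*c_{q'}^*c_qc_p$ with $p'=p\pm k$ and $q'=q\pm k$. Bound the expectation of each by $\frac{\om_p}{\om_{p'}}\|c_qc_p\Xi\|^2+\frac{\om_{p'}}{\om_p}\|c_{q'}c_{p'}\Xi\|^2$, and use \eqref{c1}.
\end{proof}

\begin{lemma}\label{lem:apriori}
For each $\epsilon>0$ we have $H\ge\frac12H_0-k_F^{1+\epsilon}$. The part $H'$ of $H$ that changes $\cN$ satisfies
\begin{equation}\label{hop}
|\langle\Xi,H'\Xi'\rangle|\prec\|(H_0+k_F)^{1/2}\Xi\|\,\|(H_0+k_F)^{1/2}\Xi'\|.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{ap1}, \eqref{b1} and \eqref{c2}, for $R\ge\frac12$,
\begin{align*}
\sum_{|k|>R}v_k|\langle\Xi,B_{-k}B_k\Xi'\rangle|&\prec\big(R^{-2}\|H_0^{1/2}\Xi\|+k_F^{1/2}\|\Xi\|\big)\|H_0^{1/2}\Xi'\|,\\
\sum_{|k|>R}v_k|\langle D_k\Xi,B_k\Xi'\rangle|&\prec R^{-1/2}\|H_0^{1/2}\Xi\|\|H_0^{1/2}\Xi'\|.
\end{align*}
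Taking $R=\frac12$ gives \eqref{hop}.

Now let $R=k_F^{\epsilon/3}$. Since $\rho_k^*\rho_k\ge0$, we have $\no{\rho_k^*\rho_k}\ge-|L_k|-\cN$. So the terms of $W$ with $|k|\le R$ are bounded below by $-CR^2k_F-CRk_F^{-1}\cN$. For $|k|>R$ we drop $B_k^*B_k$ and use the two displayed estimates. On the subspace $\cN=n$, apply \eqref{ap2} with $1+nk_F^{-1/2}$ in place of $R$, and then \eqref{ap1}. This bounds the terms of $\cQ$ with $|k|>R$ from below by $-k_F^{-1/3}H_0$. Finally $\pm\Delta\prec k_F^{-1}H_0$.
\end{proof}

\subsection{The sum of squares}
Let $X_{k,u}$ and $X_{pq}$ be the operators $Z$ for $\varphi=\psi=\tau$. Put
\[
A_p=c_p+d_p[\tau,\tau],\qquad\bA=\sum_p\om_pA_p^*A_p,\qquad\bD=\sum_p\om_pd_pd_p^* .
\]
In this subsection $d_p=d_p[\tau,\tau]$.

\begin{prop}\label{prop:sos}
We have $|E_*|\prec k_F$, $\bD=\cO(k_F^{-1})$, and
\begin{equation}\label{sos}
H=E_*+\bA+\bD+\cC+\frac12\sum_{|k|\le\sqrt{k_F}}v_kD_k^*D_k+\cR,\qquad\pm\cR\prec k_F^{-1/2}\cM .
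\end{equation}
Moreover, for $\Lambda\le k_F$,
\begin{equation}\label{low}
\sum_{\om_p\le\Lambda}d_p^*d_p\prec\Lambda k_F^{-1}\cN_++k_F^{-1/2}\cM .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: two identities.} We have $\sum_p\om_pc_p^*d_p=\sum_{k,u}2\la_{k,u}b_{k,u}^*X_{k,u}$. Also $[b_{k,u},b_{k,u'}^*]=\delta_{uu'}(1-n_u-n_{u-k})$. Expanding and using \eqref{ric}, we find
\begin{equation}\label{id1}
2\Re\sum_p\om_pc_p^*d_p+\sum_p\om_p\sum_{q\sim p}X_{pq}^*X_{pq}=W_B+2\sum_{k,u}(\tau_kh_k\tau_k)(u,u)(1-n_u-n_{u-k}).
\end{equation}
By \eqref{lune}, $0\le(\tau_kh_k\tau_k)(u,u)\le Ck_Fv_k^2$. So the terms with $n$ are bounded by $Ck_F^{-1}\cN$, and the constant is $\prec k_F$ by \eqref{c2}. This constant is $\sum_k\Tr(P_k-2h_k\tau_k)=-E_{\rm corr,bos}$. Indeed $\Tr P_k=\frac1\pi\int Q_k$, while \eqref{int} gives $2\Tr h_k\tau_k=-\frac1\pi\int\frac{tQ_k'}{1+Q_k}=\frac1\pi\int\log(1+Q_k)$.

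Next, $\sum_qX_{pq}^*X_{pq}-d_p^*d_p=\sum_{q,r\sim p}(c_rX_{pq})^*c_qX_{pr}$. For $q,r\sim p$ we have $[c_r,X_{pq}]=-f_p(q,r)c_s^*$ and $[c_s,X_{pr}]=f_p(r,q)c_q^*$. Hence
\begin{equation}\label{id2}
\sum_{q\sim p}X_{pq}^*X_{pq}=d_p^*d_p+d_pd_p^*+\gamma_p+\Gamma_p,\qquad\gamma_p=\sum_{q,r\sim p}f_p(q,r)f_p(r,q)\ge0,
\end{equation}
where
\[
\Gamma_p=\sum_{q,r\sim p}\Big(c_r^*[X_{pq}^*,X_{pr}]c_q-2\Re f_p(q,r)X_{pr}c_sc_q-f_p(q,r)f_p(r,q)(n_s+2n_q)\Big).
\]

\emph{Step 2: we show $\sum_p\om_p|\ev{\Gamma_p}|\prec k_F^{-1/2}\ev{\cM}$.} The constants in $[X_{pq}^*,X_{pr}]$ cancel. What remains is a sum of four operators $\sum_yg_yc_{y+j}^*c_y$, with $|g_y|\le Cv_{p-q}v_{p-r}(\om_p+\om_q)^{-1}(\om_p+\om_r)^{-1}$. By the Hardy bound, the first term of $\Gamma_p$ contributes at most
\[
C\sum_p\Big(\sum_qv_{p-q}\om_q^{-1/2}\|\cN^{1/2}c_q\Xi\|\Big)^2\prec k_F^{-2}\ev{\cN^2}\le2k_F^{-1}\ev{\cM}.
\]
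For the second term, note that $\om_p|f_p(q,r)|\le Cv_{p-q}$ and $\sum_{p,r}\|X_{pr}^*\Xi\|^2\le C\ev{\cN_+}$. Apply the Hardy bound for each fixed $l=p-r$. The contribution is at most
\[
C\ev{\cN_+}^{1/2}\Big(\sum_{l,p}\Big(\sum_qv_{p-q}\|c_{q-l}c_q\Xi\|\Big)^2\Big)^{1/2}\prec k_F^{-1}\ev{\cN_+}^{1/2}\ev{\cN H_0}^{1/2}\le k_F^{-1/2}\ev\cM .
\]
For the third term use $\om_pf_p(q,r)f_p(r,q)\le C(v_{p-q}^2+v_{p-r}^2)/\Theta$. Fix $s$ or $q$, and the argument of $v$. The remaining sum of $1/\Theta$ is $O(k_F)$ by \eqref{lune}. So this term contributes at most $Ck_F^{-1}\ev\cN$.

\emph{Step 3: the exchange energy.} With $l=u+u'-k$,
\[
\sum_p\om_p\gamma_p=\sum_k\sum_{u,u'\in L_k}(\la_{k,u}+\la_{k,u'})\tau_k(u,u')\tau_l(u,u').
\]
We have $E_{\rm corr,ex}\prec k_F$, by $2v_kv_l\le v_k^2+v_l^2$, \eqref{lune} and \eqref{c2}. By \eqref{first}, the symmetry in $k,l$ and the Hardy bound, the last display differs from $E_{\rm corr,ex}$ by at most
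\[
C\sum_k\hat V_kv_k\sum_{u,u'\in L_k}\la_{k,u}^{-1/2}v_{u-(k-u')}\om_{k-u'}^{-1/2}\prec k_F^{-1/2}\sum_k\hat V_kv_k|L_k|^{1/2}\le Ck_F^{-1/2}.
\]
Now combine \eqref{id1} and \eqref{id2}, use \eqref{ap2} with $R=\sqrt{k_F}$, and use Lemma \ref{lem:exch}. This gives \eqref{sos}. The bound \eqref{low} follows from \eqref{id2}, Step 2, \eqref{lat2} and $\sum_qX_{pq}^*X_{pq}\prec k_F^{-2}\cN_+$.

\emph{Step 4: the operator $\bD$.} Cauchy--Schwarz for the part $ccc$ of $d_p^*$, and (R) for the part $c^*c^*c$, give
\[
\|d_p^*\Xi\|^2\le2\|f_p\|_2^2\sum_{q,r}\|c_rc_sc_q\Xi\|^2+C\sum_{q,r}f_p(q,r)^2\|\cN_+c_q\Xi\|^2 .
\]
We have $\om_p\|f_p\|_2^2\le Ck_F^{-1}$ and $\sum_{p,r}\om_pf_p(q,r)^2\le Ck_F^{-1}$. Since $(q,r,s)$ determines $p$, we conclude that $\bD\le Ck_F^{-1}\cN_+^3$.
\end{proof}

\subsection{The cubic term}
\begin{lemma}\label{lem:F}
Let $d_p$ and $Z$ come from any admissible families, and let $\|\chi\|_\infty\le1$. Both operators
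\[
F=\sum_{u\in L_k}\chi_u(Z_{k,u}-c_{u-k}d_u)\qquad\text{and}\qquad F=\sum_{u\in L_k}\chi_ud_{u-k}c_u
\]
satisfy $\|F\Xi\|\prec k_F^{-1/2}\|\cN_+^{3/2}\Xi\|$. Moreover, for vectors $\varphi,\psi$ on $L_k$ with bounded entries, and $\varphi',\psi'$ as in \eqref{rot},
\begin{equation}\label{bconj}
U^*\big(b_k(\varphi)+b_{-k}^*(\psi)\big)U=b_k(\varphi')+b_{-k}^*(\psi')+\cO(k_F^{-1/2}).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{b1} and \eqref{lune}, $\|d_p^*\Xi\|\le C\sum_qv_{p-q}(k_F/\om_q)^{1/2}\|\cN_+^{1/2}c_q\Xi\|$. The Hardy bound gives $\sum_pd_pd_p^*\prec k_F^{-1}\cN_+^2$. By Cauchy--Schwarz, $\sum\chi_ud_{u-k}c_u$ and $\sum\chi_ud_uc_{u-k}$ obey the stated estimate. Next,
\begin{equation}\label{cd}
Z_{k,u}-c_{u-k}d_u=d_uc_{u-k}-\sum_{r\in B_F}f_u(r,u-k)c_r^*c_{r-k}^* .
\end{equation}
After summation against $\chi_u$, the kernel of the last term is bounded by $C\sum_{u\in L_k}v_{r-u}/\om_u$. Its $\ell^2$-norm is $\prec k_F^{-1/2}$, by the Hardy bound and \eqref{lat2}. This proves the first claim.

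With $d_p=d_p[0,K]$ it follows that
\[
[b_k(\chi),-\cK]=\sum_u\chi_u(c_{u-k}d_u+d_{u-k}c_u)=b_{-k}^*(K\chi)+\cO(k_F^{-1/2}).
\]
Integrating as in Proposition \ref{prop:conj} gives \eqref{bconj}.
\end{proof}

Define $\beta_k(\chi)=\sum_u\chi_u(b_{k,u}+X_{k,u})=b_k((1+\tau)\chi)+b_{-k}^*(\tau\chi)$. With $g_k=\frac12(1-e^{2K_k})\one$, whose entries are $O(\hat V_k)$, we have
\[
\beta_k(e^{2K_k}\one)=B_k+\eta_k,\qquad\eta_k=b_{-k}^*(g_k)-b_k(g_k)=-\eta_{-k}^* .
\]
Since $\eta_k$ commutes with $D_{-k}$, we have $\Re\sum_{|k|\le R}v_kD_k^*\eta_k=0$. So for every $R$,
\begin{equation}\label{cub}
\cC=2\Re\sum_kv_kD_k^*\hat\beta_k,\qquad\hat\beta_k=B_k+1_{|k|\le R}\,\eta_k .
\end{equation}

\begin{prop}\label{prop:N}
For each $\epsilon>0$ we have $H\ge E_*+\frac1{10}\cN-k_F^\epsilon$.
\end{prop}
\begin{proof}
Take $R=k_F^{1/9}$ in \eqref{cub}. For bounded $\chi$, Lemma \ref{lem:F} gives $\beta_k(\chi)=\sum\chi_uc_{u-k}A_u+F$. By \eqref{lat2} and \eqref{ap1}, $\|\beta_k(\chi)\Xi\|^2\prec k_F\ev{\bA+\cM}$. By \eqref{ap1} again, the terms with $|k|\le R$ in \eqref{cub} are $\prec Rk_F^{-1}k_F^{1/3}k_F^{1/2}\ev{\bA+\cM}$. The other terms are at most
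\[
C\|\cN_+^{1/2}\Xi\|\Big(\sum_{|k|>R}v_k^2\Big)^{1/2}\Big(\sum_k\|B_k\cN_+^{1/2}\Xi\|^2\Big)^{1/2}\prec R^{-1/2}\ev\cM .
\]
So $\pm\cC\prec k_F^{-1/18}(\bA+\cM)$, and \eqref{sos} yields
\begin{equation}\label{glob}
H\ge E_*+\tfrac12\bA-k_F^{-1/20}\cM .
\end{equation}

Let $\Xi$ be a normalized ground state of $H-\cN/10$ in one particle number sector, with eigenvalue $E$. We may assume $E\le E_*$. Since $\cN\le2H_0$, Lemma \ref{lem:apriori} gives $\ev{H_0}\prec k_F$. Let $\Xi_n$ be the component of $\Xi$ with $\cN=n$, and let $g(n)=(n+1)^{1/2}$. The usual localization formula (cf.\ \cite{LS}) and \eqref{hop} give
\[
\langle g(\cN)\Xi,(H-\cN/10-E)g(\cN)\Xi\rangle=-\tfrac12\sum_{n,n'}(g(n)-g(n'))^2\langle\Xi_n,H'\Xi_{n'}\rangle\prec k_F .
\]
Lemma \ref{lem:apriori}, applied to $g(\cN)\Xi$, now gives $\ev{\cN_+H_0}\prec k_F\ev{\cN_+}$. That is, $\ev\cM\prec\ev{\cN_+}$. With $\Lambda=k_F^{1-\epsilon/2}$ we obtain from \eqref{low}
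\[
\ev\cN\le4\ev\bA+2\sum_{\om_p\le\Lambda}\ev{d_p^*d_p}+\ev{H_0}/\Lambda\le4\ev\bA+o(1)\ev{\cN_+}+k_F^{2\epsilon/3}.
\]
Inserting this in \eqref{glob} gives $E\ge E_*+(\frac18-\frac1{10}-o(1))\ev\cN-k_F^\epsilon\geq E_*-k_F^\epsilon$.
\end{proof}

\section{The spectral gap}\label{sec:gap}
\subsection{Normal form}
Put $G=(1+H_0)^{1/2}$ and $\hat G=(1+H_0/k_F)^{1/2}$. By \eqref{ct}, $U^*c_pU-c_p$ and $Uc_pU^*-c_p$ are $\cO(\sigma_p)$. Since $\sum\om_p\sigma_p^2\prec k_F$, it follows that
\begin{equation}\label{GU}
\hat GU^{\pm1}\hat G^{-1}=\cO(1).
\end{equation}
Proposition \ref{prop:conj} and \eqref{bconj} give, for $\chi$ with bounded entries,
\begin{equation}\label{At}
U^*A_pU=A_p'+\cO(k_F^{-1}\sigma_p),\qquad U^*\beta_k(\chi)U=b_k(e^{-K}\chi)+\cO(k_F^{-1/2}),
\end{equation}
where $A_p'=c_p+d_p'$ and $d_p'=d_p[e^{-K}-1,0]$. The operator $\He=\sum\om_pA_p'^*A_p'$ commutes with $\cN$ and annihilates $\Omega$.

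From now on $R=k_F$ in \eqref{cub}. We claim that for all $j$ and a fixed $a$,
\begin{equation}\label{beta}
\sum_kv_k\|\cN_+^j\hat\beta_kU\Xi\|\prec k_F^{-1/2}\|\cN_+^{j+a}G\Xi\|.
\end{equation}
For $|k|\le k_F$ this follows from \eqref{At}, \eqref{b2} and $\sum_{|k|\le k_F}v_k\le C$. For $|k|>k_F$ it follows from \eqref{b2}, \eqref{GU} and $\sum_{|k|>k_F}v_k^2\le Ck_F^{-3}$.

\begin{prop}\label{prop:nf}
We have $U^*HU=E_*+\He+\cV$ with $G^{-1}\cV G^{-1}=\cO(k_F^{-1/2})$. Also
\begin{equation}\label{dp}
\|d_p'\Xi\|\prec\sigma_p\om_p^{-1/2}\|\cN_+^{1/2}H_0^{1/2}\Xi\|.
\end{equation}
For all small $\eta>0$, on the subspace $\cN\le k_F^\eta$,
\begin{equation}\label{coer}
H_0\le k_F^{C\eta}\He,\qquad\cN\le(2+o(1))\He,
\end{equation}
where $C$ does not depend on $\eta$.
\end{prop}
\begin{proof}
By \eqref{lat1} and \eqref{lat2}, for $p\in L_k$,
\begin{equation}\label{ws}
\sum_{u\in L_k}\frac{\om_u^{-1}+\om_{u-k}^{-1}}{(\la_{k,p}+\la_{k,u})^2}\prec\min\{\la_{k,p}^{-1},k_F\la_{k,p}^{-2}\}.
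\end{equation}
The right side is at most $C(\om_yw_y)^{-1}$ for both $y=p$ and $y=p-k$. Let $Z_{k,p}=b_k((e^{-K}-1)e_p)$. We estimate $\|Z_{k,p}\Xi\|$ by Cauchy--Schwarz, using $\|b_{k,u}\Xi\|\le\|c_u\Xi\|$ and \eqref{ws}. Then (R) gives \eqref{dp}.

For these $Z$ the last term in \eqref{cd} is absent. So $\sum_u\chi_u(c_{u-k}A_u'+d_u'c_{u-k})=b_k(e^{-K}\chi)$. For $\chi=(1-e^K)e_p$ the right side is $Z_{k,p}$. Using \eqref{ws} again, and $d_u'=\cO(k_F^{-1})$, we get on $\cN\le k_F^\eta$
\[
\|d_p'\Xi\|\le k_F^{C\eta}\sigma_p\om_p^{-1/2}\big(\|\He^{1/2}\Xi\|+k_F^{-1}\|H_0^{1/2}\Xi\|\big).
\]
Insert this in $c_p=A_p'-d_p'$. Summing the squares with weight $\om_p$, and using $\sum\sigma_p^2\prec1$, gives the first bound in \eqref{coer}. Summing without the weight, and using $\sum\sigma_p^2/\om_p\prec k_F^{-1}$ and $\om_p\ge\frac12$, gives the second.

It remains to conjugate \eqref{sos}. The contribution of $U^*\bA U-\He$ is bounded by \eqref{At}, \eqref{dp} and $\sum\om_pk_F^{-2}\sigma_p^2\prec k_F^{-1}$. That of $\cC$ is bounded by \eqref{cub} and \eqref{beta}. The operator $\bD$ and the sum over $D_k^*D_k$ are $\cO(k_F^{-1/2})$. Finally, $\cR$ changes $\cN$ by at most $4$. Hence $\hat G^{-1}\cR\hat G^{-1}=\cO(k_F^{-1/2})$, and \eqref{GU} applies.
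\end{proof}

\subsection{Low-lying eigenvectors}
\begin{prop}\label{prop:gap}
On $\cH_N$, the operator $H$ has a simple lowest eigenvalue $E$, and $|E-E_*|\prec k_F^{-1/2}$. The rest of its spectrum lies above $E+1-o(1)$. On $\cH_{N\pm1}$ we have $H\ge E+\frac12-o(1)$. The normalized ground state $\Psi=U\Phi$ has total momentum zero, and for a suitable phase
\begin{equation}\label{Phi}
G(\Phi-\Omega)=\cO(k_F^{-1/2}).
\end{equation}
\end{prop}
\begin{proof}
The spectrum in each sector is discrete. Fix $\theta\in(0,1)$. Put $n_0=2$ on $\cH_N$ and $n_0=1$ on $\cH_{N\pm1}$; this is the least nonzero value of $\cN$. Let $\Phi$ be a normalized eigenvector of $U^*HU$ in one of these sectors, with eigenvalue $E'\le E_*+\theta n_0/2$. By Lemma \ref{lem:apriori}, \eqref{GU} and $\cN\le3N$, we have $\|G\Phi\|\le k_F^C$.

Fix a small $\eta$. Let $\Pi$ be a spectral projection of $\cN$ inside $[1,k_F^{4\eta}]$. Testing the eigenvalue equation with $\Pi\Phi$ and using \eqref{coer}, we get
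\begin{equation}\label{test}
\|G\Pi\Phi\|\le k_F^{C\eta}\|G^{-1}\Pi\cV\Phi\|.
\end{equation}
For $0\le j\le J$ let $\Pi_j$ project on $k_F^{\eta(2-j/J)}\le\cN\le k_F^{\eta(3+j/J)}$. The weights $\cN_+^s$ in the definition of $\cO$ are arbitrary. Therefore $G^{-1}\Pi_j\cV(1-\Pi_{j+1})G^{-1}$ is smaller than any power of $k_F$, which we write as $O(k_F^{-\infty})$. For small $\eta$, \eqref{test} gives
\[
\|G\Pi_j\Phi\|\le k_F^{-1/4}\|G\Pi_{j+1}\Phi\|+O(k_F^{-\infty}).
\]
As $J$ is arbitrary, $\|G\Pi_0\Phi\|=O(k_F^{-\infty})$.

Write $\Phi=\Phi^<+\Pi_0\Phi+\Phi^>$, where $\cN<k_F^{2\eta}$ on $\Phi^<$ and $\cN>k_F^{3\eta}$ on $\Phi^>$. Then
\[
\langle\Phi^>,(U^*HU-E')\Phi^>\rangle=-\langle\Phi^>,\cV(\Phi^<+\Pi_0\Phi)\rangle=O(k_F^{-\infty}).
\]
By Proposition \ref{prop:N} and Lemma \ref{lem:gron}, the left side is at least $\|\Phi^>\|^2$. So $\|\Phi^>\|=O(k_F^{-\infty})$. Lemma \ref{lem:apriori} and \eqref{GU} then give $\|G\Phi^>\|=O(k_F^{-\infty})$.

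Now use \eqref{test} with $\Pi$ the projection on $1\le\cN\le k_F^{3\eta}$. It gives $\|G\Pi\Phi\|\le k_F^{-1/2+C\eta}\|G\Phi\|$. Since $\eta$ is arbitrarily small,
\[
G(\Phi-\langle\Omega,\Phi\rangle\Omega)=\cO(k_F^{-1/2}).
\]
This is impossible in $\cH_{N\pm1}$, and it cannot hold for two orthonormal vectors in $\cH_N$. One such eigenvector exists, since $|\langle\Omega,\cV\Omega\rangle|\prec k_F^{-1/2}$. Its eigenvalue satisfies $(E-E_*)\langle\Omega,\Phi\rangle=\langle\Omega,\cV\Phi\rangle$, which gives the bound on $E-E_*$. Finally, $H$ and $U$ conserve momentum, and $\langle\Omega,\Phi\rangle\ne0$.
\end{proof}

\section{Analysis of the error terms}\label{sec:pull}
Let $\Psi=U\Phi$ be the ground state. The purpose of this section is the following pointwise bound.

\begin{prop}\label{prop:A}
We have $\|A_p\Psi\|\prec k_F^{-3/2}(\om_pw_p)^{-1/2}$ for all $p\in\Z^3$.
\end{prop}

We use the notation
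\[
x_p=\|GU^*A_p\Psi\|,\qquad\|\Xi\|_-=\|G^{-1}U^*\Xi\|\le\|\Xi\|.
\]
By \eqref{Phi}, \eqref{ct}, \eqref{c1} and \eqref{b2}, for every $j$ and every $\chi$ with bounded entries,
\begin{equation}\label{start}
c_q\Psi=\cO(k_F^{-1/2}),\qquad\sum_qv_{p-q}\|\cN_+^jc_q\Psi\|\prec k_F^{-3/2},\qquad b_k(\chi)\Phi=\cO(1).
\end{equation}

\subsection{The pull-through formula}
For $p\notin B_F$, with $k=p-q$,
\[
J_p:=[c_p,W]=\sum_{q\sim p}v_kc_q^*\rho_k+\sum_{q\not\sim p}v_k\rho_kc_q .
\]
By (R), \eqref{b1} and \eqref{c2}, $J_p=\cO(1)$. The part of $J_p$ that contains $D_k$ is $\cO(k_F^{-1})$.

\begin{lemma}\label{lem:comm}
We have $[A_p,H]=(\om_p+\delta_p)A_p+R_p$ with $R_p=R^1+\dots+R^5$. Here, for $p\notin B_F$ and $k=p-q$,
\[
R^1=\sum_{q\sim p}c_q^*\beta_k(4h_k\tau_ke_p),\qquad R^2=\sum_{q\sim p}v_kc_q^*D_k,\qquad R^3=\sum_{q\not\sim p}v_k\rho_kc_q,
\]
$R^4$ consists of the terms \emph{(W1)} and \emph{(W3)} of $[d_p[\tau,\tau],W]$, and $\|R^5\Psi\|\prec k_F^{-3/2}$.
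\end{lemma}
\begin{proof}
Let $d_p=d_p[\tau,\tau]$. Then
\[
[d_p,H_0]-\om_pd_p=\sum_{q\sim p}c_q^*\big(2b_k((h\tau-\tau h)e_p)-2b_{-k}^*((h\tau+\tau h)e_p)\big).
\]
Add the part $\sum_{q\sim p}c_q^*(2b_k(Pe_p)+2b_{-k}^*(Pe_p))$ of $J_p$. By \eqref{ric}, the result is $R^1$. The rest of $J_p$ is $R^2+R^3$.

The terms (W2) cancel. Indeed, $b_k(\tau e_p)$ and $b_{-k}^*(\tau e_p)$ produce $\pm v_k\langle\one,\tau e_p\rangle\rho_k$ with opposite signs.

All other terms go into $R^5$. By the Hardy bound and \eqref{f}, the kernels in (W4) have norm $\prec k_F^{-1}\|\Theta^{1/2}f_p\|_2\le Ck_F^{-3/2}$. The coefficient of $c_p$ in (W5) is at most $C\sum(v_{p-q}^2+v_{p-r}^2)/\Theta\le Ck_F^{-1}$, and \eqref{start} applies. Finally, $[d_p,\Delta]-\delta_pd_p$ has kernel $\prec k_F^{-1}(1+\Theta/k_F)|f_p|$. Its norm is $\prec k_F^{-2}$, because $\|\Theta f_p\|_2\prec1$ by \eqref{c2}.
\end{proof}

The eigenvalue equation now gives
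\begin{equation}\label{pt}
(H-E+\om_p+\delta_p)A_p\Psi=-R_p\Psi .
\end{equation}
Here $A_p\Psi\in\cH_{N\pm1}$, where $H\ge E$, and $|\delta_p|\le\om_p/2$.

\begin{lemma}\label{lem:pt}
We have $\|A_p\Psi\|\le2\om_p^{-1}\|R_p\Psi\|$, and
\[
x_p+\om_p^{1/2}\|A_p\Psi\|\prec\min\{\|R_p\Psi\|_-,\ \om_p^{-1/2}\|R_p\Psi\|\}+k_F^{-5}.
\]
\end{lemma}
\begin{proof}
The first bound is immediate from \eqref{pt}. For the second, let $\Xi=U^*A_p\Psi$. We have $c_yA_p=-A_pc_y+\{c_y,d_p\}$ and $\sum_y\om_y\|\cN_+^j\{c_y,d_p\}\Psi\|^2\prec\|\Theta^{1/2}f_p\|_2^2$. With \eqref{GU} and \eqref{Phi}, this shows $\hat G\Xi=\cO(1)$ uniformly in $p$. So the part of $G\Xi$ with $\cN>k_F^\eta$ is $O(k_F^{-\infty})$, with any weight $\cN_+^j$. Apply Proposition \ref{prop:nf} to the remaining part, on which $\cN\ge1$. This gives $x_p^2\prec\langle A_p\Psi,(H-E)A_p\Psi\rangle+k_F^{-10}$. Now test \eqref{pt} with $A_p\Psi$.
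\end{proof}

\subsection{Estimates on the remainders}
\begin{lemma}\label{lem:R4}
We have $\|R^4\Psi\|\prec k_F^{-1}$ and $\|R^4\Psi\|_-\prec k_F^{-3/2}$.
\end{lemma}
\begin{proof}
The terms (W1) are $\cO(\sigma_p)$, by (R) and $J_y=\cO(1)$. The terms (W3) have the form $\sum_lv_l\alpha_l\no{\rho_la_{p-l}}$, with $|\alpha_l|\le C\sum_qv_{p-q}/\om_q\prec k_F^{-1}$. So they are $\cO(k_F^{-1})$, by the argument used for $J_p$. This proves the first bound. The same arguments show that the parts containing $D_l$ are $\cO(k_F^{-2})$.

The other parts sum to $\sum_lv_l(B_{-l}^*Y_l+Y_lB_l)$. Here $Y_l$ is a sum of $\alpha_la_{p-l}$ and three normal-ordered cubic polynomials. The latter are obtained from $d_p$, up to sign, by shifting one leg by $\pm l$. So $Y_l=\cO(k_F^{-1})$. Since $\eta_{-l}^*=-\eta_l$,
\[
B_{-l}^*Y_l+Y_lB_l=\hat\beta_{-l}^*Y_l+Y_l\hat\beta_l+1_{|l|\le k_F}[\eta_l,Y_l].
\]
By \eqref{beta}, the second term contributes $\prec k_F^{-3/2}$ in norm. By the dual form of \eqref{beta}, the first contributes $\prec k_F^{-3/2}$ in $\|\cdot\|_-$.

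The commutator is a normal-ordered cubic polynomial plus a multiple of $c_p$. The cubic kernel has norm $\prec\|g_l\|_\infty k_F^{-1}$. By Cauchy--Schwarz, the coefficient of $c_p$ is $\prec\|g_l\|_2k_F^{-1}$. We have $\sum_lv_l\hat V_l\le Ck_F^{-1}$ and $\sum_lv_l\hat V_l|L_l|^{1/2}\le C$. With \eqref{start}, the commutators contribute $\prec k_F^{-3/2}$.
\end{proof}

\begin{lemma}\label{lem:R123}
Suppose $c_q\Psi=\cO(\varrho)$ uniformly in $q$, where $\varrho\ge k_F^{-1}$. Then $\|R^1\Psi\|+\|R^2\Psi\|\prec k_F^{-1}$, $\|R^3\Psi\|\prec\varrho$, and
\begin{align}
\|R^1\Psi\|_-^2&\prec k_F^{-3}+\min\Big\{\sum_qv_{p-q}^2\om_q^{-1},\ k_F^{-1}\sum_{\om_y\le k_F}x_y^2\om_y^{-1}\Big\},\label{R1}\\
\|R^2\Psi\|_-+\|R^3\Psi\|_-&\prec k_F^{-1/2}\varrho+\min\Big\{k_F^{-1},\ k_F^{1/2}\sum_{|k|\le k_F}v_kx_{p-k}\Big\}.\label{R23}
\end{align}
\end{lemma}
\begin{proof}
\emph{Three auxiliary bounds.} By (R),
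\begin{equation}\label{row}
\Big\|G^{-1}\sum_qc_q^*\Xi_q\Big\|^2\le\sum_q\|\cN_+^{1/2}(G^2+\om_q)^{-1/2}\Xi_q\|^2 .
\end{equation}
For $\Xi\perp\Omega$, inspection in the occupation number basis gives
\begin{equation}\label{one}
\|G^{-1}\Xi\|^2\le k_F^{-1}\|\Xi\|^2+\sum_{\om_y\le k_F}\om_y^{-1}\|c_y\Xi\|^2 .
\end{equation}
We apply this to vectors of nonzero total momentum. The factor $\cN_+^{1/2}$ in \eqref{row} is then restored by (I).

Let $\ell_k=1+k_F^{-1}|L_k|^{1/2}$, so that $\ell_k\le Ck_F^{1/2}$ and $\sum v_k^2\ell_k^2\prec k_F^{-2}$. By \eqref{At}, $c_y\Phi=U^*A_y\Psi-d_y'\Phi+\cO(k_F^{-1}\sigma_y)$. For bounded $\chi$, the commutator $[b_k(\chi),d_y']$ is normal ordered and cubic, with kernel of norm $\prec\sigma_y$. Hence $b_k(\chi)d_y'\Phi=\cO(\sigma_y)$, by \eqref{start}. With \eqref{b1} and \eqref{b2},
\begin{equation}\label{bc}
\|b_k(\chi)c_y\Phi\|\prec k_F^{1/2}x_y+\ell_k\sigma_y .
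\end{equation}

\emph{The term $R^1$.} The entries of $h_k\tau_k$ are $O(v_k)$. So \eqref{At}, \eqref{start}, \eqref{ct}, \eqref{c1} and (R) give
\[
U^*R^1\Psi=\sum_{q\sim p}v_kc_q^*b_k(\chi_k)\Phi+\cO(k_F^{-3/2}),\qquad\|\chi_k\|_\infty\le C .
\]
The norm bound and the first alternative in \eqref{R1} follow from (R), \eqref{row} and \eqref{start}. For the second alternative, \eqref{one}, \eqref{bc} and \eqref{lat2} give
\[
\|G^{-1}b_k(\chi_k)\Phi\|^2\prec k_F^{-1}\ell_k^2+k_F\sum_{\om_y\le k_F}x_y^2\om_y^{-1}.
\]
Multiply by $v_k^2$ and sum over $k$.

\emph{The term $R^2$.} In the same way $U^*R^2\Psi=\sum v_kc_q^*U^*D_k\Psi+\cO(k_F^{-2})$, which has norm $\prec k_F^{-1}$. The commutator $[c_y,D_k]$ is zero or $\pm c_{y\pm k}$. So $\|c_yU^*D_k\Psi\|\prec\sigma_y+\|c_yD_k\Psi\|\prec\varrho$. By \eqref{one}, $\|D_k\Psi\|_-\prec k_F^{1/2}\varrho$. Then \eqref{row} gives $\|R^2\Psi\|_-\prec k_F^{-1/2}\varrho$.

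\emph{The term $R^3$.} By \eqref{bconj} and \eqref{start}, with $\chi_k=e^{K_k}\one$,
\[
U^*R^3\Psi=\sum_{q\not\sim p}v_k\big(b_{-k}^*(\chi_k)+b_k(\chi_k)\big)\tilde c_q\Phi+\cO(k_F^{-3/2}).
\]
We estimate the part with $b^*$ by duality. By \eqref{b1} and \eqref{c2} its norm is $\prec\varrho$. By \eqref{b2}, its norm after applying $G^{-1}$ is $\prec k_F^{-1/2}\varrho$.

In the part with $b$, insert \eqref{ct}. The commutator $[b_k(\chi_k),\hat d_q]$ has no linear term. Such a term would come from a double contraction, so it would be a creation operator $c_y^*$. But conservation of momentum and of particle number forces it to be a multiple of $c_p$. Hence the commutator is $\cO(\sigma_q)$, and
\[
b_k(\chi_k)\tilde c_q\Phi=b_k(\chi_k)c_q\Phi+\cO(\ell_k\sigma_q).
\]
By \eqref{c1}, $\sum_qv_{p-q}\ell_{p-q}\sigma_q\prec k_F^{-3/2}$. It remains to bound $\sum_kv_k\|b_k(\chi_k)c_{p-k}\Phi\|$. By \eqref{b2} and \eqref{Phi},
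\[
\sum_k\|b_k(\chi_k)c_{p-k}\Phi\|^2\le Ck_F\|\cN^{1/2}H_0^{1/2}\Phi\|^2\prec1 .
\]
So the whole sum is $\prec k_F^{-1}$, and its part with $|k|>k_F$ is $\prec k_F^{-3/2}$. For $|k|\le k_F$ we may use \eqref{bc} instead. This proves the bounds on $R^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
We apply Lemmas \ref{lem:comm}--\ref{lem:R123} four times, each time for all $p$.

First take $\varrho=k_F^{-1/2}$. Then $\|R_p\Psi\|_-\prec k_F^{-1}$, so $\|A_p\Psi\|\prec k_F^{-1}$. By \eqref{f} and (I), we may now take $\varrho=k_F^{-1}$.

Second, with this $\varrho$ we have $\|R_p\Psi\|\prec k_F^{-1}$. Hence
\begin{equation}\label{r2}
\|A_p\Psi\|\prec k_F^{-1}\om_p^{-1},\qquad x_p\prec k_F^{-1}\om_p^{-1/2}+k_F^{-5}.
\end{equation}

Third, by \eqref{r2} and \eqref{c1} the right side of \eqref{R23} is $\prec k_F^{-3/2}$. The first alternative in \eqref{R1} gives $x_p^2\prec k_F^{-3}+\sum_qv_{p-q}^2\om_q^{-1}$. By \eqref{lat1} and \eqref{lat2}, $\sum_{\om_y\le k_F}x_y^2\om_y^{-1}\prec k_F^{-2}$.

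Fourth, the second alternative in \eqref{R1} now gives $\|R_p\Psi\|_-\prec k_F^{-3/2}$. So $\|A_p\Psi\|\prec k_F^{-3/2}\om_p^{-1/2}$. We use this for $\om_p\le k_F$, and \eqref{r2} for $\om_p>k_F$.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:gs}}
Uniqueness, the gap and the energy asymptotics are contained in Proposition \ref{prop:gap}. Put $\varepsilon_p=k_F^{-3/2}(\om_pw_p)^{-1/2}$. By Lemma \ref{lem:coul}, both $k_F^{-1}\sigma_p$ and $k_F^{-1/2}\sigma_p\om_p^{-1/2}$ are at most $C\varepsilon_p$. Therefore \eqref{At}, \eqref{dp}, \eqref{Phi} and Proposition \ref{prop:A} give
\[
\|c_p\Phi\|\prec\varepsilon_p .
\]
By \eqref{lat2}, $\|\cN^{1/2}\Phi\|^2\prec k_F^{-2}$. By (I), $\Phi-\Omega=\cO(k_F^{-1})$. This is the norm approximation.

Now \eqref{ct} gives $\|\tilde c_p\Phi-\hat d_p\Omega\|\prec\varepsilon_p$. Since $n_\Psi(p)=\|\tilde c_p\Phi\|^2$ and $\|\hat d_p\Omega\|\prec(k_Fw_p)^{-1}$, it follows from \eqref{n0} that
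\[
|n_\Psi(p)-n_{\rm b}(p)-\tilde n_{\rm ex}(p)|\prec\varepsilon_p(k_Fw_p)^{-1}+\varepsilon_p^2\le Ck_F^{-5/2}\om_p^{-1/2}w_p^{-3/2}.
\]
This is \eqref{main2}. The right side is at most $Ck_F^{-2}(\om_pw_p)^{-1}$. By \eqref{c2}, the same holds for the quantity $k_F\nu_p^3m(p)$ in \eqref{scr}. This gives \eqref{main1}, and \eqref{lat2} gives the summed bounds.\qed

\appendix
\section{Proof of Proposition \ref{prop:sharp}}
The matrix $-K_k$ has nonnegative entries. So $-K_k\le S_k\le\frac12\sinh(-2K_k)$ entrywise, and \eqref{int} gives
\begin{equation}\label{Sbd}
S_k(p,q)\le\frac{v_k}{2\pi}\int_0^\infty\frac{(t^2+\la\la')\,dt}{(1+Q_k)(t^2+\la^2)(t^2+\la'^2)}\le\frac{v_k}{2(\la+\la')} .
\end{equation}

(a) By \eqref{Sbd}, every term of $\tilde n_{\rm ex}(\xi)-n_{\rm ex}(\xi)$ is nonnegative. Keep the term $k=l=(0,1,0)$, $\zeta=\xi$, $u=2k-\xi$, for which $\la_{k,\zeta}=\la_{k,u}=\frac12$. Here $|L_k|\ge ck_F^2$ and $\la_{k,\cdot}\le Ck_F$ on $L_k$. So $Q_k(t)\ge c$ for $t\le1$, and \eqref{Sbd} gives $S_k(\zeta,u)\le(1-c')v_k/2$ with $c'>0$. Hence $\tilde n_{\rm ex}(\xi)-n_{\rm ex}(\xi)\ge ck_F^{-2}$. Now use \eqref{main2} and Theorem \ref{thm:trial}.

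(b) Symmetrizing \eqref{n0} gives
\[
n_{\rm b}(\xi)+\tilde n_{\rm ex}(\xi)=\tfrac12\sum_{(k,\zeta)\in\cI_\xi}\sum_{u\in L_k}\big(S_k(\zeta,u)-S_l(\zeta,u)\big)^2 .
\]
There is $(k,\zeta)\in\cI_\xi$ with $|k|\le D+4$. By \eqref{Kbd} and \eqref{Sbd}, $S_k(\zeta,u)-S_l(\zeta,u)\ge ck_F^{-2}$ as soon as $|l|$ exceeds a constant. This holds for all but boundedly many of the at least $ck_F^2$ points $u\in L_k$.

(c) Take $\Sigma_*=0$, and let $H^0=H_0+W$. All our results on $H$ apply to $H^0$, since for $H^0$ we have $\delta_p=0$ and Lemma \ref{lem:exch} is not needed. Let $\Psi^0$ be the ground state of $H^0$ on $\cH_N$, with energy $E^0$. It satisfies \eqref{main1}, and $c_y\Psi^0=\cO(k_F^{-1})$.

We have $\Sigma_y\le C\min\{1,k_F^2|y|^{-2}\}$, so $\sum_y\Sigma_ym(y)\prec k_F$. If a normalized $\Psi$ satisfies the bound in (c), it follows that
\begin{equation}\label{lb}
\langle\Psi,H\Psi\rangle\ge E^0+\langle\Psi,\Delta\Psi\rangle=\langle\Psi^0,H\Psi^0\rangle+o(1).
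\end{equation}

Let $p=(0,1,k_F)$, $q=(k_F,0,0)$ and $Y=c_p^*c_q^*$. Then $\om_p+\om_q=1$ and $Y^*Y\Psi^0=\Psi^0+\cO(k_F^{-1})$. We compute
\[
Y^*[W,Y]=c_q\{c_p,J_p^*\}c_q^*+c_qJ_p^*c_q^*c_p+c_pc_p^*\big(\{c_q,J_q^*\}-J_q^*c_q\big).
\]
Here $\{c_y,J_y^*\}=\pm\sum_zv_{y-z}\no{a_z^*a_z}=\cO(k_F^{-1})$ and $J_y=\cO(1)$. So the expectation of $Y^*[W,Y]$ in $\Psi^0$ is $\prec k_F^{-1}$. Also $\Delta\Psi^0=\cO(1)$. Using $H^0\Psi^0=E^0\Psi^0$, we find that the normalized vector $Y\Psi^0/\|Y\Psi^0\|$ has energy
\[
\langle\Psi^0,H\Psi^0\rangle+1-\Sigma_p+\Sigma_q+o(1).
\]
Passing from Riemann sums to integrals over the unit sphere,
\[
\Sigma_p-\Sigma_q\longrightarrow\frac g{(2\pi)^3}\int_{S^2}\theta_3^2\big(|\theta_3|-|\theta_1|\big)\,d\theta=\frac g{16\pi^2}>1 .
\]
By \eqref{lb}, $\Psi$ is not a ground state.\qed

\end{document}
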